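\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\begin{center}
\textbf{\LARGE The Painlev\'e test and the Painlev\'e property of polynomial Hamiltonian systems}

\medskip
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Movable singularities are investigated for an arbitrary non-autonomous polynomial Hamiltonian system with one degree of freedom. A finite tree of Newton diagrams assigns to the system finitely many functions, called residues. The movable singularities reached along curves of finite length are all algebraic if and only if the residues are constant. The Painlev\'e test is shown to be necessary and sufficient for the Painlev\'e property, and symplectic charts covering all poles are obtained. No assumption is made on the degree or the nondegeneracy of the Hamiltonian. It is also shown that algebraic singularities can accumulate along a curve of infinite length, which answers a question of Filipuk and Halburd.
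\end{abstract}

\section{Introduction}

A polynomial Hamiltonian system with one degree of freedom is a system
\begin{equation}\label{sys}
\frac{dx}{dz}=-\frac{\partial H}{\partial y},\qquad
\frac{dy}{dz}=\frac{\partial H}{\partial x},
\end{equation}
where $H$ is a polynomial in $(x,y)$ whose coefficients are holomorphic in a domain $D\subset\C$. For the first, second and fourth Painlev\'e equations, Chiba \cite{Chi} used the weights of the Newton diagram to study the meromorphy of solutions and to build symplectic charts at the poles. The present paper decides, for every $H$, whether such conclusions hold.

If the total degree of $H$ is at most one, solutions have no singularities. Otherwise a substitution $y\mapsto y+\lambda x$ with a suitable constant $\lambda$ brings $H$ to the form
\begin{equation}\label{monic}
H=b(z)x^d+\sum_{j<d}b_j(y,z)x^j,\qquad d\ge2,\quad b\not\equiv0.
\end{equation}
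We assume (\ref{monic}) throughout.

Let $\F$ be the algebraic closure of the field of meromorphic functions on $D$, and let $'=d/dz$. For a finite sum $\phi=\sum c_\alpha y^\alpha$ with $\alpha\in\mathbb Q$ and $c_\alpha\in\F$, put
\[
K_\phi(\xi,y,z)=H(\phi+\xi,y,z)+\sum_{\alpha\ne-1}\frac{c_\alpha'}{\alpha+1}\,y^{\alpha+1}.
\]
We call $\phi$ a \emph{balance} if all its exponents are $\ge-1$ and
\[
K_\phi(u/y,y,z)=y^hP(u,z)+(\text{lower powers of }y),\qquad h>0,\quad P\not\equiv0,\quad P(0,z)\equiv0.
\]
Thus a balance is an approximate solution of the Hamilton--Jacobi equation at $y=\infty$. Its \emph{residue} is the coefficient $\rho=c_{-1}$. There are at most $d$ balances. They are computed in finitely many steps, together with a discrete set $\Sigma\subset D$ of fixed singularities. The following will be proved.

\begin{itemize}
\item All singularities in $D\setminus\Sigma$ that are reached along curves of finite length are algebraic if and only if all residues are constant (Thm.\ref{main}).
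\item All solutions are meromorphic on the universal covering of $D\setminus\Sigma$ if and only if the system passes the Painlev\'e test. In this case at most $d$ polynomial Hamiltonian charts cover all poles (Thm.\ref{PP}).
\item A system (\ref{sys}) without movable branching has no movable singularities other than poles (Thm.\ref{PP}).
\item The first statement is false for curves of infinite length. The third is false for non-Hamiltonian systems and for two degrees of freedom (Sec.5).
\end{itemize}

In Sec.2, the single Newton diagram of \cite{Chi} is replaced by a tree of diagrams. The construction is the Newton--Puiseux algorithm, modified so that each step is a time-dependent canonical transformation.

In Sec.3, the first statement is proved. The property in question is Shimomura's quasi-Painlev\'e property, which he established for $y''=cy^{2k}+z$ \cite{Shi}. That it follows from the existence of formal series solutions was shown by Filipuk and Halburd \cite{FH} for $y''=\sum a_j(z)y^j$. Kecker \cite{Kec} proved the same when $H$ consists of two terms $\alpha_1(z)x^{N+1}+\alpha_2(z)y^{M+1}$ and terms of lower weighted degree. His theorem is the closest earlier result known to us. Blow-up methods for such systems are developed in \cite{KF}, and for quartic Hamiltonians in \cite{DK1}.

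The proofs in \cite{Shi,FH,Kec} follow the idea of Painlev\'e, Hukuhara, and Hinkkanen and Laine \cite{HL} (see also \cite{GLS}): a corrected energy stays bounded. Their correction is rational, and the curve is deformed to avoid its poles. We keep the idea, but glue local Hamiltonians by smooth cut-off functions, so that the curve is never deformed. A related chart-by-chart use of the energy, for the first Painlev\'e equation, is due to Duistermaat and Joshi \cite{DJ}.

In Sec.4, the Painlev\'e property is characterized, and the charts of \cite{Chi} for Okamoto's space of initial conditions \cite{Oka} are extended to all systems having it. Regularizing coordinates were derived from Laurent series by Hu and Yan \cite{HY}; the point here is that no singularity escapes the charts. Dell'Atti and Kecker \cite{DK2} list the Painlev\'e Hamiltonians whose Newton polygon has one interior lattice point. Our criterion has no such restriction, but we do not derive a list of normal forms from it.

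In Sec.5, the hypotheses are shown to be necessary. In particular we answer the question, left open in \cite{FH}, whether algebraic singularities can accumulate for an equation $y''=\sum a_j(z)y^j$. An example outside that class was found by Smith \cite{Smi}.

\section{Newton diagrams}

\subsection{Weighted coordinates}

Let $\phi$ be a finite sum as above, $\rho$ its coefficient of $y^{-1}$, and $K=K_\phi$. A function of $z$ may be subtracted from $K$. The substitution $x=\phi+\xi$ turns (\ref{sys}) into
\[
y'=\partial K/\partial\xi,\qquad \xi'=-\partial K/\partial y-\rho'/y.
\]
For a rational weight $\beta$, put $\xi=uy^\beta$ and $a=\beta+1$. Regard $K$ as a function of $(u,y,z)$ and denote its partial derivatives by subscripts. Then
\begin{equation}\label{eq}
\frac{y'}{y}=y^{-a}K_u,\qquad u'=-y^{-a}(yK_y+\rho'),\qquad
\frac{dK}{dz}=K_z-\rho'\,\frac{y'}{y}.
\end{equation}
We write $K=y^hP(u,z)+(\text{lower powers of }y)$, and call $P$ the principal part for the weight $\beta$. The largest exponent of $y$ in a finite sum is denoted by $\deg$, with $\deg0=-\infty$.

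\subsection{The tree of diagrams}

Write $K=\sum k_j(y,z)\xi^j$ and $\ell_j(t)=\deg k_j+jt$. An \emph{input} is a tuple $(\phi,K,\mu,\beta^+)$, with $\mu\ge1$, such that
\begin{equation}\label{input}
\ell_j<\ell_\mu\ \ (j<\mu),\qquad \ell_j\le\ell_\mu\ \ (j>\mu),\qquad \ell_\mu>t+1\qquad\text{at }t=\beta^+,
\end{equation}
and such that $\mu\ge2$ or $\ell_\mu(\beta^+)>0$. The first input is $(0,H,d,\beta^+)$ with $\beta^+$ large.

Given an input, let $\beta$ be the largest $t<\beta^+$ at which one of the following holds:
\begin{equation}\label{stop}
\ell_j(t)=\ell_\mu(t)\ \text{for some }j<\mu;\qquad
\ell_\mu(t)=t+1;\qquad \ell_\mu(t)=0;\qquad t=-1.
\end{equation}
Such a $t$ exists, because the second equation has a solution $t<\beta^+$ if $\mu\ge2$, and the third has one if $\ell_\mu(\beta^+)>0$. The input together with $\beta$ is a \emph{vertex}. It carries the data $u,a,h,P$ of Sec.2.1. We have $h=\ell_\mu(\beta)\ge a$, and $P$ has degree $\mu$ in $u$. Vertices are of three types, and each has a set of \emph{marked points} $c\in\F$.

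\begin{center}
\begin{tabular}{|c|c|c|}
\hline
type & condition & marked points\\ \hline\hline
slow & $h=a$ & none\\ \hline
fast & $h>a$, $h\ne0$ & the roots of $P$\\ \hline
polar & $h=0>a$ & the roots of $P_u$\\ \hline
\end{tabular}
\end{center}

Let $\mu_c$ be the multiplicity of a marked point $c$ as a root of $P-P(c)$. If $h<0$ and $\mu_c=1$, we call $c$ a \emph{saddle} and stop there. Every other marked point produces a child, with input
\begin{equation}\label{child}
\bigl(\phi+cy^\beta,\ K+\Delta-P(c),\ \mu_c,\ \beta\bigr),\qquad
\Delta=\begin{cases}c'y^a/a&(a\ne0),\\ 0&(a=0).\end{cases}
\end{equation}
Here $P(c)=0$ unless the vertex is polar. Since $a<h$, the new Hamiltonian has principal part $P(c+u)-P(c)$ for the weight $\beta$. Hence (\ref{child}) is again an input.

The top vertex has $\beta\ge1/(d-1)$. Along a descending path $a$ and $h$ decrease strictly, and by (\ref{stop}) neither jumps over $0$. Let $T^+$ be the subtree of vertices with $h\ge0$. Its leaves are slow or polar. Its other vertices are fast, and at each of them the numbers $\mu_c$ add up to $\mu$.

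\begin{lemma}\label{tree}
The tree is finite. The balances are exactly the sums $\phi+c/y$, where $c$ is a marked point of a fast vertex with $a=0$. Each polar vertex lies below exactly one balance, each balance has a polar vertex below it, and there are at most $d$ polar vertices.
\end{lemma}

\begin{proof}
Suppose that there is an infinite path. Along it $\mu$ is nonincreasing, hence eventually constant, and eventually every vertex is fast with $\beta\ne-1$. At such a vertex the first equation in (\ref{stop}) holds, so $P$ is not a monomial. Since $P$ has a root of multiplicity $\mu$, it is a multiple of $(u-c)^\mu$ with $c\ne0$. Thus $\beta=\deg k_{\mu-1}-\deg k_\mu$ belongs to the group generated by $1$ and the exponents of $\phi$. No new denominators appear, and so $\beta\to-\infty$. If $\mu\ge2$, then $h-a\to-\infty$, contrary to $h\ge a$. If $\mu=1$, then $h$ becomes negative and the path ends at a saddle. Hence the tree is finite.

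The sums in the statement are balances by (\ref{input}). Conversely, let $\psi=\sum c_\alpha y^\alpha$ be a balance. For $K_\psi$ there is $j\ge1$ with $\ell_j(t)>\max(\ell_0(t),t+1)$ at $t=-1$, and hence for all $t\ge-1$. For such a weight $t$, the degree of $K_\psi$ exceeds $t+1$ and its principal part vanishes at $u=0$.

Let $\psi_t$ be the part of $\psi$ with exponents $>t$. Passing from $K_\psi$ to $K_{\psi_t}$ translates $u$ by $c_t$ plus terms of negative degree, and adds terms of degree $\le t+1$. Hence $K_{\psi_t}$ has degree $>t+1$, and its principal part has the root $c_t$. If $c_t\ne0$, this principal part is not a monomial. By induction, the construction stops at each exponent of $\psi$, meets only fast vertices on the way, and reaches $\psi$.

A path to a polar vertex passes once through $a=0$. Below a balance we have $a<0$, so the leaves of $T^+$ there are polar. Finally, the numbers $\mu$ of the leaves of $T^+$ add up to $d$.
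\end{proof}

For the child produced by $c$, put $u^+=\xi y^{-\beta^+}=uy^{\beta-\beta^+}$. This is the coordinate $u$ of the parent minus $c$. For the top vertex put $u^+=0$. By (\ref{input}) and the choice of $\beta$, every vertex satisfies
\begin{equation}\label{exp}
y^{-h}K=\sum_{j\le\mu}\kappa_j(y,z)u^j+u^\mu\sum_{j>\mu}\kappa_j(y,z)(u^+)^{j-\mu},\qquad \deg\kappa_j\le0,
\end{equation}
and the part of degree zero of the first sum is $P$. We fix a common denominator $N$ of all weights in the tree.

\subsection{Fixed singularities}

The marked points generate a finite extension of the field of meromorphic functions on $D$. They are therefore meromorphic on a connected finite branched covering $\widetilde D\to D$. Let $\Sigma$ be the projection to $D$ of the following points:
\begin{itemize}
\item the branch points of the covering and the poles of the marked points;
\item the zeros of the leading coefficients of the polynomials $P$;
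\item the points where two distinct marked points of one vertex coincide.
\end{itemize}
The set $\Sigma$ is closed and discrete in $D$. For $z_*\notin\Sigma$ we choose a point of $\widetilde D$ over $z_*$. All coefficients in the tree then become holomorphic near $z_*$.

\subsection{Series solutions}

A \emph{formal solution} at $z_*$ is a solution in formal Laurent series in some root of $z-z_*$. Its order in $z-z_*$ is denoted by $\ord$. It \emph{follows} the balance $\phi$ if $\ord y<0$ and $\ord\bigl(y(x-\phi)\bigr)>0$ for some determination of $y^{1/N}$. If $z_*\notin\Sigma$ and the determination is given, at most one balance is followed.

At a polar vertex, let $n$ be the least common denominator of $\beta$ and the exponents of $\phi$, and put $y=w^{-n}$. The positive integer $A=-na$ is called the \emph{index} of the vertex. Now $K$ is a polynomial in $(u,w)$ which equals $P$ at $w=0$. If the residue above the vertex is constant, (\ref{eq}) becomes
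\begin{equation}\label{polar}
nw^{A-1}u'=K_w,\qquad nw^{A-1}w'=-K_u.
\end{equation}
Near a point $(u,w,z)=(u_*,0,z_*)$ with $P_u(u_*,z_*)\ne0$, this is equivalent to the holomorphic system
\begin{equation}\label{reg}
\frac{dz}{dw}=-\frac{nw^{A-1}}{K_u},\qquad \frac{du}{dw}=-\frac{K_w}{K_u}.
\end{equation}
On the solution through that point, $z-z_*$ has a zero of order exactly $A$ at $w=0$. Thus $x$ and $y$ are convergent Laurent series in $(z-z_*)^{1/A}$, and they follow the balance above the vertex.

In the next lemma the residues need not be constant.

\begin{lemma}\label{formal}
Let $(x,y)$ be a formal solution at $z_*\notin\Sigma$ in which $x$ or $y$ has negative order. Then $\ord y<0$. For each determination of $y^{1/N}$ there is a polar vertex with $\ord u\ge0$, and the residue above this vertex satisfies $\rho'(z_*)=0$.
\end{lemma}

\begin{proof}
Suppose $\ord y\ge0$. Then $\ord H=d\ord x<0$, while $dH/dz=\partial H/\partial z$ has order at least $\ord H$. This is impossible, so $\ord y<0$.

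Descend from the top as long as there is a child in $T^+$ with $\ord u^+>0$. At the last vertex put $\lambda=h\ord y+\mu\min(0,\ord u)$. By (\ref{exp}), $\ord K_z\ge\lambda$. If the vertex is fast or $\ord u<0$, then also $\ord K=\lambda<0$. In the last equation of (\ref{eq}), the left side would have order $\lambda-1$ and the right side order at least $\min(\lambda,-1)$, a contradiction.

Hence the vertex is slow or polar, and $\ord u\ge0$. If it were slow, the first equation of (\ref{eq}) would give $\ord(y'/y)\ge0$, whereas this order is $-1$. So it is polar. Then $K$ and $K_z$ have nonnegative order, so $\rho'y'/y=K_z-dK/dz$ has order $>-1$. Thus $\rho'(z_*)=0$.
\end{proof}

\section{The quasi-Painlev\'e property}

Let a solution be continued holomorphically along a curve $\gamma$ in $D$ up to, but not including, its end point $z_*$. We call it \emph{algebraic at $z_*$} if, on a final part of $\gamma$, it is given by convergent Laurent series in a root of $z-z_*$ with finite principal parts. Regular points and poles are included.

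\begin{theorem}\label{main}
For every polynomial Hamiltonian (\ref{monic}), the following are equivalent.
\begin{enumerate}
\item[(i)] All residues are constant.
\item[(ii)] At every point of $D\setminus\Sigma$, each balance is followed by a formal solution.
\item[(iii)] Whenever $\gamma$ has finite length and ends at $z_*\in D\setminus\Sigma$, every solution continued along $\gamma$ is algebraic at $z_*$.
\item[(iv)] Statement (iii) holds with some discrete set in place of $\Sigma$.
\end{enumerate}
\end{theorem}

The solutions of (\ref{reg}) give (i)$\Rightarrow$(ii), and Lemma \ref{formal} gives (ii)$\Rightarrow$(i). The implication (iii)$\Rightarrow$(iv) is trivial. In Secs.3.1--3.3 we assume (i), so that $\rho'=0$ in (\ref{eq}), and prove (iii). There $z$ ranges over a small disk about $z_*\notin\Sigma$. The implication (iv)$\Rightarrow$(i) is proved in Sec.3.4.

\subsection{Saddles}

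We use the Briot--Bouquet theorem with a parameter (see \cite{IKSY}; the majorant proof is uniform in the parameter). Let $F(w,Y,\lambda)$ be holomorphic near $(0,0,\lambda_0)$, with $F(0,0,\lambda)=0$. Suppose that no eigenvalue of $F_Y(0,0,\lambda_0)$ is a positive integer. Then $w\,dY/dw=F$ has a solution $Y(w,\lambda)$, holomorphic near $(0,\lambda_0)$, with $Y(0,\lambda)=0$.

\begin{lemma}\label{saddle}
Let $c$ be a saddle of a vertex, and put $y=w^{-N}$. There are functions $\psi(w,z)$ and $g_0(w,z)$, holomorphic near $(0,z_*)$, with $\psi(0,z)=c(z)$ and the following property. Put $\Delta=y^ag_0$ and $\widetilde K=K+\Delta$. Then, near $(u,w,z)=(c(z_*),0,z_*)$,
\[
\widetilde K=y^h(u-\psi)g,\qquad |d\widetilde K/dz|\le C|\widetilde K|,
\]
where $g$ is holomorphic and nonzero. A solution which lies on $u=\psi$ and satisfies $(w,z)\to(0,z_*)$ is algebraic at $z_*$.
\end{lemma}

\begin{proof}
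Write $K=y^hG(u,w,z)$ and $m=N(h-a)\ge1$. By (\ref{eq}),
\begin{equation}\label{BB}
w\frac{du}{dw}=\frac{NhG-wG_w}{G_u},\qquad w\frac{dz}{dw}=-\frac{Nw^m}{G_u}.
\end{equation}
Take $Y=(u-c(z),z-z_0)$, with parameter $z_0$ near $z_*$. Since $c$ is a simple root of $P=G|_{w=0}$, the eigenvalues are $Nh<0$ and $0$. The Briot--Bouquet solutions therefore exist. The map $(w,z_0)\mapsto(w,z)$ is locally invertible, so they sweep out an invariant surface $u=\psi(w,z)$.

Let $\Delta$ be the termwise primitive of $\psi_zy^\beta$ with respect to $y$. Since $a<h<0$, no logarithm occurs, and $\Delta=y^ag_0$ with $g_0$ holomorphic. The computation of Sec.2.1, applied to $\phi+\psi y^\beta$, shows that (\ref{eq}) holds for $\tilde u=u-\psi$ and $\widetilde K$.

The invariance of $\tilde u=0$ means that $\widetilde K(0,y,z)$ does not depend on $y$. It is $O(y^h)$, so it vanishes. The function $y^{-h}\widetilde K=G+w^mg_0$ is holomorphic and equals $P$ at $w=0$. Hence it is $\tilde ug$ with $g\ne0$. In the variables $(\tilde u,y,z)$ we get $d\widetilde K/dz=\widetilde Kg_z/g$.

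On the surface, the second equation of (\ref{BB}) reads $dz/dw=w^{m-1}\times(\text{nonzero holomorphic function})$. This gives the last assertion.
\end{proof}

\subsection{A glued energy}

Let $S$ be one of the following trees:
\begin{itemize}
\item $S=T^+$; in this case put $\epsilon=1$;
\item $S$ consists of one child of a polar vertex and all its descendants; in this case put $\epsilon=0$.
\end{itemize}
Denote the top vertex of $S$ by $o$, and indicate the data of a vertex $v$ by a subscript.

Choose $M$ so large that all marked points lie in $|u|<M-1$, and that each $|P|/|u|^\mu$ is bounded below for $|u|\ge M$. Next choose $\delta<1/2$ small, and then $R$ large. We require that the disks $|u_v-c|\le2\delta$ about the marked points of each vertex be disjoint, and that Lemma \ref{saddle} apply on those about saddles. Since $u^+=uy^{\beta-\beta^+}$, we may also require
\begin{equation}\label{nest}
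|y|>R,\quad |u_v|\le2M\quad\Longrightarrow\quad |u_v^+|<\delta/2.
\end{equation}

Fix a smooth function $\chi:\C\to[0,1]$ which equals $1$ on $|t|\le1$ and $0$ on $|t|\ge2$. On the region $\Omega=\{|y|>R,\ |u_o^+|<\delta\}$, with a branch of $y^{1/N}$ chosen, define
\begin{align*}
W&=K_o+\sum_{v\in S\ \mathrm{fast}}\ \sum_{c}\chi\Bigl(\frac{u_v-c}{\delta}\Bigr)\Delta_{v,c},\\
U&=\epsilon+|W|+\sum_{v\in S\ \mathrm{slow}}\chi\Bigl(\frac{u_v}{M}\Bigr)|y|^{a_v}.
\end{align*}
Here $c$ runs over the marked points of $v$, and $\Delta_{v,c}$ is given by (\ref{child}) or by Lemma \ref{saddle}.

The \emph{cell} of $v\in S$ is the set where $|u_v^+|<\delta$ and, if $v$ is fast, $|u_v-c|\ge\delta$ for all marked points $c$. A \emph{saddle disk} is a set $|u_v-c|<\delta$ with $c$ a saddle of a vertex $v\in S$. By (\ref{nest}), the cells and the saddle disks partition $\Omega$.

\begin{proposition}\label{energy}
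On the cell of $v$, the function $U$ is comparable to $\Lambda_v=|y|^{h_v}(1+|u_v|)^{\mu_v}$. On a saddle disk, $U=|\widetilde K|$. Along every solution in $\Omega$,
\begin{equation}\label{gron}
|dU|\le CU\,|dz|.
\end{equation}
\end{proposition}

\begin{proof}
Consider a point of the cell of $v$. Near it, the cut-offs on the path from $o$ to $v$ equal $1$. By (\ref{nest}) and the disjointness of the disks, all other cut-offs vanish, except those belonging to $v$ itself. The sum along the path telescopes by (\ref{child}). Dropping the subscript $v$, we get
\[
W=K+\sum_c\chi\Bigl(\frac{u-c}{\delta}\Bigr)\Delta_c\quad\text{if $v$ is fast},\qquad W=K\quad\text{otherwise}.
\]
In the same way $W=\widetilde K$ on a saddle disk. Saddles occur only when $\epsilon=0$, so there the claims follow from Lemma \ref{saddle}.

On the cell, (\ref{exp}) gives $|K|+|K_z|\le C\Lambda$ and
\[
y^{-h}K=P(u,z)+o(1)(1+|u|)^\mu+O(|u^+|)\,|u|^\mu\qquad(y\to\infty).
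\]
The constant in $O$ does not depend on $\delta$. For small $\delta$ and large $R$, it follows that $|K|\ge\Lambda/C$ where $|u|\ge M$. Where $|u|\le M$ we have $u^+=o(1)$ and $\Lambda\asymp|y|^h$. If $v$ is fast, $u$ stays away from the roots of $P$, so $|K|\ge\Lambda/C$ there too.

We can now compare $U$ with $\Lambda$. If $v$ is fast, then $|\Delta_c|\le C|y|^a=o(\Lambda)$, so $|W|\asymp\Lambda$. If $v$ is slow, the last term of $U$ equals $|y|^h$ on $|u|\le M$. If $v$ is polar, then $\epsilon=1=|y|^h$. Since $\epsilon\le\Lambda$, we obtain $U\asymp\Lambda$ in all three cases.

Finally, $|dK/dz|=|K_z|\le C\Lambda$. The cut-offs belonging to $v$ are supported in $|u|\le2M$, where (\ref{eq}) gives
\[
|y'/y|+|u'|\le C|y|^{h-a}.
\]
Each cut-off multiplies $|y|^a$, or $y^a$ times a holomorphic function of $(y^{-1/N},z)$. Since $h\ge a$, the differential of the product is at most $C|y|^a|y|^{h-a}|dz|\le C\Lambda|dz|$. This proves (\ref{gron}).
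\end{proof}

Along a solution, $U$ is locally Lipschitz in the arc length. By Gronwall's inequality, on a curve of finite length $U$ is bounded, and it cannot tend to zero unless it vanishes identically.

\subsection{Algebraic singularities}

We prove (i)$\Rightarrow$(iii). Recall Painlev\'e's lemma: a solution of a holomorphic system extends holomorphically to the end point if it has a cluster value there within the domain of the system. We may therefore assume that $|x|+|y|\to\infty$ along $\gamma$.

\medskip
\noindent\textbf{Step 1: the solution enters a polar chart.}
Take $S=T^+$. All cut-offs vanish when $|u_o|>2M$. So $U=1+|H|$ when $y$ is bounded and $|x|$ is large, and we use this formula also for $|y|\le R$. There (\ref{gron}) holds, because $|H|\asymp|x|^d$ and $|\partial H/\partial z|\le C|x|^d$. Choose a continuous branch of $y^{1/N}$ on each arc of $\gamma$ where $|y|>R$. Then $U$ is defined and satisfies (\ref{gron}) on a final part of $\gamma$. Hence $U$ is bounded.

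It follows that $y\to\infty$. Since $U\asymp\Lambda_v$, the solution eventually avoids all cells with $h>0$. The cells with $h=0$ are open and disjoint, so it stays in one of them, and there $u$ is bounded. If this vertex were slow, then $y'/y=K_u$ would be bounded, and so would $y$. Thus the vertex is polar, and $w\to0$ in the chart (\ref{polar}).

\medskip
\noindent\textbf{Step 2: a noncritical cluster value.}
Suppose that $u$ has a cluster value $u_*$ with $P_u(u_*,z_*)\ne0$. The solutions of (\ref{reg}) through points near $(u_*,0,z_*)$ are graphs over a fixed disk $|w|<r$. Take a point of $\gamma$ at which our solution is near $(u_*,0,z_*)$ and after which $|w|<r$. By uniqueness, it stays on one graph from then on. This graph has $z=z_*$ at $w=0$. So the solution is algebraic by Sec.2.4.

\medskip
\noindent\textbf{Step 3: convergence to a critical point.}
Otherwise the cluster set of $u$, being connected, is a single root of $P_u(\cdot,z_*)$. Thus $u-c(z)\to0$ for a marked point $c$. Let $S$ now be the tree whose top vertex $o$ is the child produced by $c$. The solution eventually stays in the corresponding region $\Omega$.

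By (\ref{child}), $K_o=K+\Delta-P(c)$ tends to zero. All other terms of $W$ and $U$ are bounded by negative powers of $|y|$. Hence $U\to0$, and so $U\equiv0$ on a final part of $\gamma$. Since $U>0$ on every cell, the solution lies in a saddle disk and satisfies $\widetilde K=0$. It is algebraic by Lemma \ref{saddle}. This proves (iii). \hfill$\Box$

\subsection{Logarithmic singularities}

If a residue is not constant, its derivative is nonzero on an open set. The next proposition therefore gives (iv)$\Rightarrow$(i) and completes the proof of Thm.\ref{main}.

\begin{proposition}\label{log}
Let $z_*\notin\Sigma$, and suppose that $\rho'(z_*)\ne0$ for some residue $\rho$. Then there is a solution, continued along a curve of finite length ending at $z_*$, which is not algebraic at $z_*$. It has nontrivial monodromy along closed loops in every neighborhood of $z_*$.
\end{proposition}

\begin{proof}
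Take a polar vertex below the balance, and let $k(z)$ be the leading coefficient of its polynomial $P$. Put $y=e^s$, with $s$ in the half strip $\operatorname{Re}s>s_0$, $|\operatorname{Im}s|<2\pi n+1$, where $s_0$ is large. Then
\[
K=P(u,z)+O(e^{-s/n})(1+|u|)^d.
\]
For $z$ near $z_*$ and $|E|<1$, consider the equation $K=E-\rho'(z)s$. By Rouch\'e's theorem in the variable $us^{-1/\mu}$, it has a holomorphic solution $u(s,z,E)$ with
\[
u=\bigl(-\rho'(z)/k(z)\bigr)^{1/\mu}s^{1/\mu}(1+o(1)),\qquad K_u=\mu ku^{\mu-1}(1+o(1)).
\]
With unknowns $(z,E)$, the system (\ref{eq}) becomes
\[
\frac{dz}{ds}=\frac{e^{as}}{K_u},\qquad \frac{dE}{ds}=\bigl(K_z+\rho''(z)s\bigr)\frac{e^{as}}{K_u}.
\]
Since $a<0$, the right sides are $O(e^{as/2})$. By Cauchy's estimates, so are their derivatives in $(z,E)$ on a smaller domain. Successive approximation from $s=+\infty$ yields a solution, holomorphic in the half strip, with $(z,E)\to(z_*,0)$. It satisfies $dz/ds\ne0$ and
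\begin{equation}\label{asy}
z(s)-z_*=C_0e^{as}s^{1/\mu-1}(1+o(1)),\qquad C_0\ne0.
\end{equation}

The image of the real half line has finite length. Along it $K\sim-\rho'(z_*)s$ grows like $\log|z-z_*|$. If the solution were algebraic, $K$ would be a Laurent series in a root of $z-z_*$, which cannot grow in this way.

By (\ref{asy}), $(z(s+\sigma)-z_*)/(z(s)-z_*)\to e^{a\sigma}$ locally uniformly in $\sigma$ as $s\to+\infty$. The limit equals $1$ at $\sigma=2\pi in$. By Hurwitz's theorem, for large real $s$ there is $\sigma=2\pi in+o(1)$ with $z(s+\sigma)=z(s)$. The segment $[s,s+\sigma]$ is thus mapped to a small closed loop.

If $(x,y)$ returned to its value along this loop, then $e^\sigma=1$, and so $\sigma=2\pi in$. Then $w$, $u$ and $K$ would return as well. But $K$ changes by $-2\pi in\rho'(z_*)+o(1)\ne0$.
\end{proof}

\section{The Painlev\'e property and the space of initial conditions}

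\subsection{The criterion}

We say that (\ref{sys}) passes the \emph{Painlev\'e test} if, at every $z_*\in D\setminus\Sigma$, each balance is followed by a formal solution and all formal solutions are Laurent series in $z-z_*$. We say that it has \emph{no movable branching} if every point outside some discrete set has a neighborhood in which no solution has nontrivial monodromy along a closed loop.

\begin{theorem}\label{PP}
For every polynomial Hamiltonian (\ref{monic}), the following are equivalent.
\begin{enumerate}
\item[(i)] All residues are constant, and every polar vertex has index $A=1$.
\item[(ii)] The system passes the Painlev\'e test.
\item[(iii)] Every solution extends meromorphically to the universal covering of $D\setminus\Sigma$.
\item[(iv)] The system has no movable branching.
\end{enumerate}
In this case each of the at most $d$ polar vertices defines a chart
\begin{equation}\label{chart}
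x=\phi+uw^{n+1},\qquad y=w^{-n},
\end{equation}
with $dx\wedge dy=-n\,du\wedge dw$ for fixed $z$. In this chart the system is Hamiltonian, with the polynomial Hamiltonian $-K/n$. Near each of its poles over $D\setminus\Sigma$, every solution is holomorphic in one of these charts.
\end{theorem}

\begin{proof}
Assume (i). At a polar vertex $\beta=-1-1/n$, which gives (\ref{chart}), and (\ref{polar}) is the stated Hamiltonian system. Let a solution be singular at the end point $z_*\notin\Sigma$ of a curve of finite length. By Step 1 of Sec.3.3, $w\to0$ and $u$ is bounded in one of the charts. By Painlev\'e's lemma, $(u,w)$ is holomorphic at $z_*$. So $z_*$ is a pole.

Suppose that a solution is meromorphic in an open disk whose closure lies in $D\setminus\Sigma$. Its poles are countable, so each boundary point is the end of a segment in the disk which avoids them. The solution thus extends meromorphically across each boundary point, and hence to a larger disk. Therefore a germ at the center of any disk in $D\setminus\Sigma$ extends to the whole disk. This proves (iii) and the assertions on the charts. Clearly (iii) implies (iv).

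Still assuming (i), Lemma \ref{formal} shows that each formal solution has nonnegative order either in $(x,y)$ or in one of the charts. A formal solution of nonnegative order of a holomorphic system is determined by its initial value, so it is the holomorphic solution. Together with Thm.\ref{main}, this proves (ii).

Conversely, assume (ii) or (iv). The residues are constant, by Thm.\ref{main} or Prop.\ref{log} respectively. Fix a polar vertex, with $\phi=\sum c_\alpha y^\alpha$ and all $c_\alpha\not\equiv0$. Choose $z_*$ outside the exceptional sets so that all $c_\alpha(z_*)\ne0$. Choose $u_*\ne0$ with $P_u(u_*,z_*)\ne0$. By assumption, the solution $(x,y)$ obtained from (\ref{reg}) is single valued about $z_*$.

One turn about $z_*$ replaces $w$ by $\tilde w=\zeta w+O(w^2)$, where $\zeta=e^{2\pi i/A}$. Since $y=w^{-n}$ is unchanged, $\tilde w=\zeta w$ and $\zeta^n=1$. The function
\[
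x=\sum c_\alpha(z)w^{-n\alpha}+uw^{-n\beta}
\]
is unchanged too. Comparing its terms in decreasing order of $\alpha$ gives $\zeta^{n\alpha}=1$ for all $\alpha$, and then $\zeta^{n\beta}=1$. By the minimality of $n$, the integers $n$, $n\alpha$, $n\beta$ have no common divisor. Hence $\zeta=1$ and $A=1$.
\end{proof}

\subsection{The first, second and fourth Painlev\'e equations}

Suppose that the top vertex is fast and that its polynomial $P$ has simple roots. All later vertices then have $\mu=1$, and $h-a$ keeps its value at the top. Each root leads to one balance and to one polar vertex, of index $n(h-a)$. The set $\Sigma$ is contained in the zeros of $b$ and of the discriminant of $P$. Kecker's class \cite{Kec} is the case where $P$ consists of its leading and constant terms.

For $H=\frac12x^2-2y^3-f(z)y$, the top vertex has $\beta=3/2$ and $h-a=1/2$. The balances are
\[
\pm2y^{3/2}\pm\tfrac12f\,y^{-1/2}-\tfrac12f'\,y^{-1},
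\]
and $n=2$, $A=1$. The criterion is the classical condition $f''=0$. For $f=z$, (\ref{chart}) gives Painlev\'e's coordinates $x=2w^{-3}+\frac12zw-\frac12w^2+uw^3$, $y=w^{-2}$, which were obtained by a weighted blow-up in \cite{Chi}.

For $H=\frac12x^2-\frac12y^4-\frac12zy^2-\alpha y$, the balances are
\[
\pm\bigl(y^2+\tfrac12z\bigr)+\bigl(\pm\alpha-\tfrac12\bigr)y^{-1},
\]
and $n=A=1$.

For $H=x^2y-xy^2-2xyz-2\kappa_0x+2\theta_\infty y$, substitute $y\mapsto y-x$. The top vertex has $\beta=1$, $h-a=1$ and $P=u(1-u)(2u-1)$. Thus $n=A=1$. The three families of Laurent series in \cite[Sec.2.3]{Chi} correspond to the three roots, so the residues are constant by Lemma \ref{formal}.

For the three Painlev\'e equations $\Sigma$ is empty, and Thm.\ref{PP} shows that all solutions are meromorphic on $\C$.

\section{Sharpness of the hypotheses}

\subsection{Curves of infinite length}

The Hamiltonian $H=\frac12x^2-\frac12y^5-zy$ gives the equation
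\begin{equation}\label{quint}
y''=\tfrac52y^4+z,
\end{equation}
which is one of Shimomura's equations up to scaling. Its balances are $\pm y^{5/2}$. So the residues vanish, and Thm.\ref{main}(iii) holds with $\Sigma=\emptyset$.

\begin{theorem}\label{inf}
For every $z_*\in\C$ there is a solution of (\ref{quint}), continued holomorphically along a curve of infinite length converging to $z_*$, which is not algebraic at $z_*$.
\end{theorem}

By part 4 of the main theorem of \cite{FH}, a non-algebraic end point for such an equation is an accumulation point of algebraic singularities. This means that arbitrarily near $z_*$ there are segments starting on the curve along which the solution reaches an algebraic singularity. So the accumulation asked about in \cite{FH} does occur.

\begin{proof}
The curve $X^2=Y^5+1$ has genus two, and $dY/X$, $Y\,dY/X$ form a basis of its holomorphic differentials. Their periods $(\Omega_1,\Omega_2)$ form a lattice of rank four in $\C^2$. Choose $r$ so that every point of $\C^2$ lies within distance $r$ of the lattice, in the maximum norm. For each of the finitely many lattice vectors of norm at most $2r+2$, fix a loop with these periods. We take it based at $(X,Y)=(1,0)$ and avoiding $X=0$ and infinity.

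Consider the initial condition
\begin{equation}\label{state}
x=\lambda^5,\qquad y=0,\qquad z=z_*+\theta\lambda^{-3},\qquad |\theta|\le r+1,
\end{equation}
with $|\lambda|$ large. At this point $H=\lambda^{10}/2$. Put $x=\lambda^5X$, $y=\lambda^2Y$ and $z=z_*+\lambda^{-3}\tau$. Then
\[
\frac{d\tau}{dY}=\frac1X,\qquad X\frac{dX}{dY}=\frac52Y^4+\lambda^{-8}z,\qquad
\frac{dH}{dY}=-\lambda^{-1}\frac YX.
\]
Choose a lattice vector $(\Omega_1,\Omega_2)$ within distance $r$ of
\[
\bigl(-\theta,\ -(r+2)\lambda^{11}/|\lambda|^{11}\bigr),
\]
and let $Y$ run along the projection of its loop. By continuous dependence on $\lambda^{-1}$, the solution exists along the whole loop, and $X$, $1/X$ and $\tau$ stay uniformly bounded. We thus continue $(x,y)$ holomorphically along a path which stays within $O(|\lambda|^{-3})$ of $z_*$. At the end of the path,
\[
y=0,\quad X=1+o(1),\quad \tau=\theta+\Omega_1+o(1),\quad
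H=\tfrac12\lambda^{10}-\lambda^{-1}\bigl(\Omega_2+o(1)\bigr),
\]
uniformly as $|\lambda|\to\infty$.

The end point is again of the form (\ref{state}), with $\lambda_1=\lambda X^{1/5}$ and $|\theta_1|\le r+o(1)$. By the choice of $\Omega_2$,
\[
\tfrac12|\lambda_1|^{10}=|H|\ge\tfrac12|\lambda|^{10}+|\lambda|^{-1}.
\]
So the step can be repeated indefinitely, and $|\lambda_k|\to\infty$. The concatenated path converges to $z_*$. It contains a sequence of points, tending to its end, at which $y=0$ and $x\to\infty$.

By Lemma \ref{formal}, an algebraic solution with unbounded $x$ satisfies $y\to\infty$. Hence our solution is not algebraic at $z_*$. The length of the path is infinite by Thm.\ref{main}.
\end{proof}

\subsection{Other polynomial systems}

The non-Hamiltonian system $x'=xy^2$, $y'=y^2$ has the general solution $y=(z_*-z)^{-1}$, $x=Ce^y$. It has no branching, but it has movable essential singularities.

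Let $p,q$ be momenta conjugate to $x,y$, and put $\mathcal H=y^2(px+q)$. The equations for $x$ and $y$ are the same as above, and $p=C'e^{-y}$, $q=\mathcal H y^{-2}-px$ with $\mathcal H$ constant. Again all solutions are single valued. Thus the implication (iv)$\Rightarrow$(iii) of Thm.\ref{PP} extends neither to all polynomial systems in two variables nor to polynomial Hamiltonians with two degrees of freedom.

\end{document}
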